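\documentclass[12pt]{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rmk}{Remark}[section]

\def\GL{{\rm GL}}
\def\Ad{{\rm Ad}}
\def\Wh{{\rm Wh}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\bG{\mathbf{G}}
\def\bK{\mathbf{K}}
\def\bL{\mathbf{L}}
\def\bQ{\mathbf{Q}}
\def\bB{\mathbf{B}}
\def\bN{\mathbf{N}}
\def\bT{\mathbf{T}}
\def\bU{\mathbf{U}}
\def\fg{\mathfrak{g}}
\def\fk{\mathfrak{k}}
\def\fl{\mathfrak{l}}
\def\fq{\mathfrak{q}}
\def\fu{\mathfrak{u}}
\def\fn{\mathfrak{n}}
\def\fa{\mathfrak{a}}
\def\fm{\mathfrak{m}}
\def\cL{\mathcal{L}}
\def\cW{\mathcal{W}}
\def\cE{\mathcal{E}}
\def\<{\langle}
\def\>{\rangle}

\title{Whittaker functions on quasi-split real groups via total positivity}
\author{Claude}
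\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We obtain one integral formula for the minimal $K$-type Whittaker functions of all irreducible generic representations of all quasi-split real reductive groups. The integral has a positive phase, converges absolutely, and is non-zero for every such representation. It combines two results. The first is a propagation formula for cohomological induction, in which one integrates over the totally positive flags fixed by the Cartan involution. The second evaluates the Jacquet integral on a fine $K$-type of any principal series as an integral of Givental type.
\end{abstract}
\maketitle

\section{Introduction}

Over a non-Archimedean field, the formula of Shintani and Casselman--Shalika describes the Whittaker function of a generic cusp form at almost every place, and it has the same shape for all groups. At a real place the spherical case is not enough. The representations of arithmetic interest are rarely spherical, and what one needs is the Whittaker function on a minimal $K$-type. The Jacquet integral \cite{Jac} exists in general. However, it is oscillatory, it does not converge absolutely at tempered parameters, and for a cuspidal parabolic subgroup it takes the Whittaker functions of a discrete series as input.

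Formulas without these drawbacks have been found one family at a time. For spherical vectors, there are Mellin--Barnes integrals on the split classical groups (see \cite{IS} and its references), and the integral of Givental \cite{Giv} has been extended to all types \cite{GLO,Rie,Lam,Chh}. For other minimal $K$-types, there are results in small rank, such as those of Oda \cite{Oda} for ${\rm Sp}_4(\R)$, Koseki--Oda \cite{KO} for ${\rm U}(2,1)$, Miyazaki \cite{Miy} for $\GL_3(\R)$, and Hirano--Ishii--Miyazaki \cite{HIM} for $\GL_4(\R)$. In arbitrary rank, Ishii--Oda \cite{IO} and Ishii--Miyazaki \cite{IM} treat principal series of general linear groups. Chen and Cheng \cite{CC} recently derived a propagation formula from $\GL_n$ to $\GL_{n+1}$ by theta lifting, and suggested that there should be analogues for the other classical groups.

In this paper we treat every quasi-split group, including the exceptional ones, and every irreducible generic representation. We keep the idea of propagation from a smaller group, but use cohomological induction in place of theta lifting. By Vogan's classification, all representations can be reached from principal series in this way.

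\subsection{Main results}

Let $G=NAK$ be the group of real points of a connected quasi-split reductive group, with Cartan involution $\theta$, and let $\psi$ be a generic character of $N$. Complex groups are included by restriction of scalars. The character $\psi$ determines a pinning of the complexification $\bG$, with simple roots $\alpha_i$, and $\theta$ preserves the corresponding totally positive flags of Lusztig.

Consider a partial flag variety of $\bG$ on which $\theta$ acts. Its totally positive part is an orthant $\R_+^d$, with coordinates attached to a reduced word $(i_1,\dots,i_d)$. Let $C\subset\R_+^d$ be the fixed locus of $\theta$. In \S\,\ref{S:flags} we attach to $C$ a $\theta$-stable parabolic subalgebra with quasi-split Levi subgroup $L$, a volume form $d\mu$, and maps $h$ and $k$ from $C$ to the positive torus and to the complexification of $K$. These maps are computed by rational operations and extraction of roots.

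\begin{thm}[Theorem \ref{T:prop}]
Let $Z$ be a Harish-Chandra module of $L$, and let $z\mapsto W^L_z$ be an intertwining map into the Whittaker functions of moderate growth. Integration over $C$ defines an intertwining map $\cW$ from the cohomologically induced module $\cL(Z)$ into the Whittaker functions of moderate growth on $G$. On a $K$-type $\tau$ in the bottom layer, with projection $p:\tau\to Z$, it is given by
\[
\cW_v(a)=\int_C e^{-\sum_l\alpha_{i_l}(a)x_l}\,W^L_{p(k(x)^{-1}v)}(ah(x))\,d\mu(x)\qquad(a\in A,\ v\in\tau).
\]
\end{thm}

It remains to treat principal series $I(\delta,\nu)$ with fine minimal $K$-types. Let $G'$ be the simply connected group whose root system $\Sigma$ consists of the indivisible restricted roots. Let $u(t)$, for $t\in\R_+^R$, run through its totally positive upper unipotent elements. After a Weyl conjugation, the parity of $\delta$ is represented by a dominant weight $\omega$ with $\<\omega,\beta^\vee\>\le2$ for all roots $\beta$. We construct an equivariant map $j$ from the fine $K$-type into the $G'$-module of highest weight $\omega$. Let $v_-$ be the lowest weight vector of the dual module.

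\begin{thm}[Theorem \ref{T:ps}]
Up to a constant independent of $\nu$ and an explicit factor made of $\Gamma$-functions, linear forms and an exponential in $\nu$, the Jacquet integral of a vector $z$ in a fine $K$-type equals
\[
a^\Lambda\int_{\R_+^R}e^{-\sum_\iota Y_\iota(a)\varphi_\iota(t)}\,\<j(z),u(t)v_-\>\,t^{(\nu-\omega)/2}\,d^\times t .
\]
Here the $Y_\iota$ are positive multiples of the simple restricted roots, viewed as characters of $A$, the $\varphi_\iota$ are Laurent polynomials with positive coefficients, and $\Lambda$ is given by \eqref{E:Lambda}. The integral converges for all $\nu$.
\end{thm}

We apply the second theorem to $L$ and insert the result into the first.

\begin{thm}[Theorem \ref{T:main}]
Let $\pi$ be any irreducible $\psi$-generic representation of $G$, and let $\tau$ be a minimal $K$-type of $\pi$. Take the flag variety and the parameters of $L$ given by Vogan's classification of $\pi$. Then the Whittaker functions of $\pi$ of type $\tau$ are
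\begin{align*}
W_v(a)=\int_C\int_{\R_+^R}&(ah(x))^\Lambda\exp\Bigl(-\sum_l\alpha_{i_l}(a)x_l-\sum_\iota Y_\iota(ah(x))\varphi_\iota(t)\Bigr)\\
&\times\<jp(k(x)^{-1}v),u(t)v_-\>\,t^{(\nu-\omega)/2}(\log t^{\rho'})^r\,d^\times t\,d\mu(x).
\end{align*}
The integral converges absolutely and is not identically zero for $v\ne0$. Here $\rho'$ is the half sum of $\Sigma^+$, and $r$ is the number of $\beta\in\Sigma^+$ with $\<\omega,\beta^\vee\>=2$ and $\<\nu,\beta^\vee\>=0$.
\end{thm}

\begin{rmk}
The representation $\pi$ need not be unitary, and its infinitesimal character may be singular. For unitary groups, the first theorem gives an elementary recursion in the rank (\S\,\ref{SS:unitary}). The second yields Mellin--Barnes integrals for fine $K$-types on every group (\S\,\ref{SS:MB}). We do not obtain a Mellin--Barnes form for an arbitrary $C$, and we do not evaluate zeta integrals here.
\end{rmk}

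Several ideas come from earlier work. Integrating Whittaker vectors over totally positive flags is the method of \cite{GLO,Rie} in the spherical case, and fixed points of involutions in total positivity are studied in \cite{Lus3}. Our passage between two real forms is modeled on Flensted-Jensen duality \cite{FJ}. Cohomological induction of functionals has been developed for reductive subgroups by Sun and by Januszewski; see \cite{Jan}. The proof of Theorem \ref{T:ps} compares the Casimir equations of a real and a complex group, in the spirit of Stade's relation \cite{Sta} between spherical Whittaker functions on $\GL_n(\R)$ and $\GL_n(\C)$. Its uniqueness step is a vector-valued version of the characterization in \cite{BO}.

After fixing notation in \S\,\ref{S:notation}, we study $C$ in \S\,\ref{S:flags}. The three theorems are proved in \S\S\,\ref{S:prop}, \ref{S:ps} and \ref{S:generic}, and \S\,\ref{S:examples} contains examples.

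\section{Notation}\label{S:notation}

\subsection{}\label{SS:setup}
Let $\bG$ be a connected complex reductive group with opposite Borel subgroups $\bB^\pm=\bT\bN^\pm$, simple roots $\alpha_i$, and Chevalley generators $e_i,f_i$ for $i\in I$. Write $\bN=\bN^+$, and let $\rho$ be the half sum of the positive roots. Gothic letters denote complex Lie algebras. Let $\chi:\bN\to\C$ be the homomorphism whose differential, also written $\chi$, sends each $e_i$ to $1$.

The pinning defines a split real form of $\bG$. For a subgroup $\mathbf H$ defined over this form, $H^s$ is the identity component of its group of real points. We put $T^+=T^s$. The pinning also defines an antiholomorphic anti-involution $g\mapsto g^*$, which fixes $T^+$ and exchanges $e_i$ and $f_i$.

Let $\theta$ be an involution of $\bG$ that preserves $\bT$ and satisfies
\begin{equation}\label{E:theta}
\theta(e_i)=f_{\sigma(i)}
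\end{equation}
for a diagram automorphism $\sigma$ with $\sigma^2=1$. Put $\bK=\bG^\theta$ and
\[
G=\{g\mid\theta(g)^*g=1\},\quad K=G\cap\bK,\quad N=G\cap\bN,\quad A=G\cap T^+ .
\]
Then $G=NAK$ is quasi-split, with Cartan involution $\theta$. Its complex conjugation sends $e_i$ to $-e_{\sigma(i)}$, so $\psi=e^{-\chi}|_N$ is a generic unitary character. Every quasi-split group with a generic unitary character arises in this way: choose the $e_i$ so that $d\psi(e_i)=-1$. We write $M=K\cap\bT$, and note that $T^+=A\times(T^+\cap K^s)$.

\subsection{}
Representations of $G$ are regarded as $(\fg,K)$-modules, and the action of $K$ is extended algebraically to $\bK$. Let $\Wh(X)$ be the space of $(\fg,K)$-maps from $X$ to the smooth functions $W$ on $G$ with $W(ng)=\psi(n)W(g)$ whose derivatives all have moderate growth. We call $X$ \emph{generic} if $\Wh(X)\neq0$. For modules of finite length we use the following known results.
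\begin{itemize}
\item[(W1)] $\Wh(X)$ is the space of continuous Whittaker functionals on the Casselman--Wallach globalization of $X$. It is an exact functor of $X$, and its dimension is preserved by parabolic induction \cite[Chapter 15]{Wal}, \cite{CHM}.
\item[(W2)] If $X$ is irreducible, then $\dim\Wh(X)\le1$ \cite{Shal}. An $L$-packet of discrete series has exactly one generic member \cite{Kos,Vog78}, \cite[\S\,11]{She08}.
\end{itemize}

\subsection{}
Since $\fg=\fn\oplus\fa\oplus\fk$ and $N^sA\cap K^s=1$, the product $N^sAK^s$ is direct and open in $G^s$. Let $v\mapsto w_v$ be a linear map from a $(\fg,K)$-module $X$ to $C^\infty(A)$. The rule
\[
W_v(nak)=e^{-\chi(n)}w_{kv}(a)
\]
defines functions both on $G=NAK$ and on $N^sAK^s$.

\begin{lm}\label{L:radial}
On either of these two sets, $v\mapsto W_v$ commutes with the right action of $\fg$ if and only if
\begin{equation}\label{E:radial}
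w_{Hv}=\partial_Hw_v\quad(H\in\fa),\qquad w_{Ev}(a)=-\chi(\Ad(a)E)\,w_v(a)\quad(E\in\fn).
\end{equation}
\end{lm}

\begin{proof}
By left and right equivariance, it suffices to test at points of $A$. There the condition for $\fk$ holds by definition, and the conditions for $\fa$ and $\fn$ are \eqref{E:radial}.
\end{proof}

Thus an element of $\Wh(X)$ also defines functions on $N^sAK^s$, which we denote by the same symbols. In particular they are defined on $T^+$, where they have polynomial growth.

\subsection{}\label{SS:semialg}
Let $C$ be an oriented semialgebraic submanifold that is closed in a Euclidean space. Continuous semialgebraic functions on $C$ have polynomial growth \cite[Proposition 2.6.2]{BCR}. So does the volume of the intersection of $C$ with a ball, by Crofton's formula. Hence rapidly decreasing forms of top degree are integrable on $C$. If $\eta$ and $d\eta$ decrease rapidly, a cut-off argument gives $\int_Cd\eta=0$.

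\section{Totally positive flags}\label{S:flags}

\subsection{Positive parametrizations}\label{SS:lusztig}
We recall some facts from \cite{Lus1,Lus2,BZ1}. For a reduced word $(i_1,\dots,i_d)$ of a Weyl group element $w$, put
\[
n(x)=\exp(x_1e_{i_1})\cdots\exp(x_de_{i_d}),\qquad N_{>0}(w)=n(\R_+^d).
\]
The set $N_{>0}(w)$ depends only on $w$ and lies in $\bB^-w\bB^-$. If $x$ is on the boundary of $\R_+^d$, then $n(x)\in N_{>0}(w')$ for some $w'$ of length less than $d$. Define $N^-_{>0}(w)$ in the same way with the $f_i$. For the longest element $w_I$, the $N_{>0}(w_I)$-conjugates of $\bB^-$ coincide with the $N^-_{>0}(w_I)$-conjugates of $\bB^+$. These are the \emph{totally positive} Borel subgroups. By \eqref{E:theta}, they are permuted by $\theta$.

For $J\subset I$, let $\bL\bU^\pm\supset\bB^\pm$ be the standard parabolic subgroups of type $J$, and put $\bQ=\bL\bU^-$. Let $w_J$ be the longest element for $\bL$. From now on $(i_1,\dots,i_d)$ is a reduced word of $w_Iw_J$. The map
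\[
x\longmapsto\bQ_x=n(x)\bQ\,n(x)^{-1}
\]
is a diffeomorphism from $\R_+^d$ onto an open subset of the real points of $\bG/\bQ$. Its image consists of the conjugates of $\bQ$ that contain a totally positive Borel subgroup. The totally positive Borel subgroups in $\bQ_x$ are the conjugates of $\bB^-$ by $n(x)N_{>0}(w_J)$.

\subsection{The fixed locus}
Assume that $\theta(\bQ)$ is conjugate to $\bQ$. Then $\theta$ acts on $\R_+^d$, and we set
\[
C=\{x\in\R_+^d\mid\theta(\bQ_x)=\bQ_x\}.
\]

\begin{prop}\label{P:C}
\noindent
\begin{itemize}
\item[(1)] $C$ is a non-empty, connected, orientable semialgebraic manifold, and it is closed in $\R^d$.
\item[(2)] There is a smooth semialgebraic map $g:C\to G^s$ of the form
\[
g(x)=n(x)h(x)\bar u(x),\qquad h(x)\in T^+,\quad\bar u(x)\in U^{-,s},
\]
such that $g(x)^{-1}\theta(g(x))$ is constant. Moreover, the involution $\theta_L=\Ad(g(x))^{-1}\theta\,\Ad(g(x))$ preserves $\bQ$, $\bL$ and $\bT$, and $\theta_L(e_i)=f_{\sigma_L(i)}$ for $i\in J$, where $\sigma_L$ is a permutation of $J$.
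\end{itemize}
\end{prop}

\begin{proof}
(1) The fixed locus of a smooth involution of a Euclidean space is a submanifold, and it is acyclic modulo $2$ by Smith theory \cite[III.7]{Bre}. Hence $C$ is non-empty, connected and orientable. Let $x$ lie in the closure of $C$ in $\R^d$. Then $\bQ_x$ is $\theta$-stable and its $\bB^+$-orbit is open. Applying $\theta$, we see that its $\bB^-$-orbit is open, so has dimension $d$. If $x$ were on the boundary of the orthant, this orbit would have smaller dimension by \S\,\ref{SS:lusztig}. So $x\in C$.

(2) For $x\in C$, the involution $\Ad(n(x))^{-1}\theta\,\Ad(n(x))$ preserves $\bQ$. It induces an involution $\theta_x$ of $\bL=\bQ/\bU^-$, defined over the split form. For a Borel subgroup $\bB$ of $\bG$, call the image of $\bB\cap\bQ$ in $\bL$ its projection. The projection of $\bB^\pm$ is $\bB_L^\pm=\bB^\pm\cap\bL$, and $\theta_x(\bB_L^+)$ is the projection of $n(x)^{-1}\bB^-n(x)$. This is $\bB_L^-$, because $n(x)\in\bB^-w_Iw_J\bB^-$ and $w_Iw_J$ keeps the positive roots of $\bL$ positive.

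Thus $\theta_x$ exchanges $\bB^\pm_L$ and preserves $\bT$. Its action on $\bT$ is independent of $x$, since $C$ is connected. We get
\[
\theta_x(e_i)=c_i(x)f_{\sigma_L(i)}\quad(i\in J),\qquad c_i(x)=c_{\sigma_L(i)}(x)\in\R^\times .
\]
Since $\theta$ permutes the totally positive Borel subgroups in $\bQ_x$, the involution $\theta_x$ permutes those of $\bL$. Hence it maps $N_{>0}(w_J)$ onto $N^-_{>0}(w_J)$, which forces $c_i(x)>0$.

Let $h_1(x)$ be the element of $T^+\cap[\bL,\bL]$ with $\alpha_i(h_1(x))=c_i(x)^{-1/2}$ for $i\in J$. Then $\theta_1=\Ad(nh_1)^{-1}\theta\,\Ad(nh_1)$ induces on $\bL$ an involution that sends $e_i$ to $f_{\sigma_L(i)}$ and is independent of $x$. There is a unique $y\in U^{-,s}$ with $\theta_1(\bL)=y\bL y^{-1}$, and uniqueness gives $\theta_1(y)=y^{-1}$. So $y^{1/2}\bL y^{-1/2}$ is $\theta_1$-stable. Put
\[
g_1(x)=n(x)h_1(x)y^{1/2},\qquad b(x)=g_1(x)^{-1}\theta(g_1(x)).
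\]
The involution $\Ad(b(x))\theta$ preserves $\bQ$ and $\bL$, and its restriction to $\bL$ is independent of $x$.

Fix $x_0\in C$, and put $\theta_L=\Ad(b(x_0))\theta$ and $z(x)=b(x)b(x_0)^{-1}$. Then $z(x)$ is real and central in $\bL$. It lies in $T^+$, because $C$ is connected and $z(x_0)=1$. From $b\,\theta(b)=1$ we get $\theta_L(z)=z^{-1}$. Therefore $g(x)=g_1(x)z(x)^{1/2}$ satisfies $g(x)^{-1}\theta(g(x))=b(x_0)$. Each step is smooth and semialgebraic in $x$.
\end{proof}

\subsection{The Levi subgroup}\label{SS:levi}
Fix any map $g$ as in Proposition \ref{P:C}, and a point $x_0\in C$. Then $g(x)g(x_0)^{-1}\in K^s$. Comparing tangent spaces, we see that $C$ is open in a $K^s$-orbit on $\bG/\bQ$.

The pair $(\bL,\theta_L)$ is of the kind considered in \S\,\ref{SS:setup}. It defines a quasi-split group $L=N_LA_LK_L$ with a generic character. Conjugation by $g(x_0)$ takes the compact form $\{l\in\bL\mid l^*l=1\}$ to a $\theta$-stable compact group. This group lies in a $\theta$-stable compact form of $\bG$, and all such forms are $\bK$-conjugate. Hence there is $\kappa\in\bK$ such that conjugation by $\gamma=\kappa g(x_0)$ embeds $L$ in $G$ and $K_L$ in $K$. We use this embedding to regard $L$ as the Levi subgroup of the $\theta$-stable parabolic subalgebra $\fq$, where
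\[
\fq=\Ad(\gamma)(\fl+\fu^+),\qquad\fu=\Ad(\gamma)\fu^+,\qquad\bar\fq=\Ad(\gamma)(\fl+\fu^-).
\]
Put
\[
k(x)=g(x)\gamma^{-1}\in\bK,\qquad S=\dim\fk/(\fk\cap\bar\fq)=\dim C .
\]
Fix a non-zero $\varpi\in\wedge^S(\fk/\fk\cap\bar\fq)^*$, viewed as a left invariant form on $\bK$, and let $d\mu=k^*\varpi$. Finally, fix an orientation of $C$.

\section{Propagation formula}\label{S:prop}

\subsection{Cohomological induction}\label{SS:coh}
For an $(\fl,K_L)$-module $Z$, let
\[
V(Z)=U(\fg)\otimes_{U(\bar\fq)}Z,\qquad\cL(Z)=\Gamma^S(V(Z)),
\]
where $\Gamma^S$ is the derived Zuckerman functor from $(\fg,K_L)$-modules to $(\fg,K)$-modules. By duality \cite[Chapter III]{KV}, $\cL(Z)$ is the module $\cL_S(Z\otimes\wedge^{\rm top}\fu^*)$ of \cite{KV}.

We use the description of $\Gamma^S$ in \cite{DV} and \cite[\S\,6.3]{Wal}, written in terms of differential forms. It is the $S$-th cohomology of the complex of regular $V(Z)$-valued forms $\zeta$ on $\bK$ that are basic for the right action of $\bK_L$. The differential is
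\[
\nabla\zeta=d\zeta+(k^{-1}dk)\wedge\zeta .
\]
The group $\bK$ acts by left translation, and $E\in\fg$ acts by
\begin{equation}\label{E:action}
(E\zeta)(k)=(\Ad(k)^{-1}E)\,\zeta(k).
\end{equation}

Let $\tau$ be a $K$-type. By a \emph{bottom layer projection} we mean a linear map $p:\tau\to Z$ such that $v\mapsto p(v)\otimes\varpi$ is equivariant for $\bK\cap\gamma\bQ\gamma^{-1}$, whose unipotent radical acts trivially on the target. It defines forms
\[
\zeta_v(k)=p(k^{-1}v)\,\varpi\qquad(v\in\tau).
\]
These are closed, since they come from forms of top degree on $\bK/(\bK\cap\gamma\bQ\gamma^{-1})$. The map $v\mapsto\zeta_v$ is $K$-equivariant.

\subsection{The formulas}
Let $W^L\in\Wh(Z)$. By Lemma \ref{L:radial}, the functions $W_z^L$ are defined on $\Omega_L=N_L^sA_LK_L^s$. On the open subset $\Omega=U^{+,s}\,\Omega_L\,U^{-,s}$ of $G^s$, put
\[
F_z(ul\bar u)=e^{-\chi(u)}W^L_z(l).
\]
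Write $\mathsf r$ and $\mathsf l$ for the right and left regular actions of $U(\fg)$. By Lemma \ref{L:radial} again, there is a function $F:\Omega\to V(Z)^*$ with
\[
F(g)(D\otimes z)=\mathsf r(\Ad(\gamma)^{-1}D)F_z(g)\qquad(D\in U(\fg)).
\]
The set $\Omega$ contains each $g(x)$ and is stable under left translation by $N^sT^+$. We have $F(ng)=e^{-\chi(n)}F(g)$ for $n\in N^s$.

\begin{thm}\label{T:prop}
For a closed $S$-form $\zeta$ and $a\in A$, the integral
\begin{equation}\label{E:general}
\cW_\zeta(a)=\int_CF(ag(x))(k^*\zeta)
\end{equation}
converges absolutely and depends only on the class of $\zeta$. These functions are the restrictions to $A$ of an element $\cW\in\Wh(\cL(Z))$. For a bottom layer projection $p$, we have
\begin{equation}\label{E:prop}
\cW_{\zeta_v}(a)=\int_C e^{-\sum_l\alpha_{i_l}(a)x_l}\,W^L_{p(k(x)^{-1}v)}(ah(x))\,d\mu(x).
\end{equation}
\end{thm}

\begin{proof}
The group $U^{-,s}$ acts algebraically on $V(Z)$ through $\Ad(\gamma)$. For $v\in V(Z)$ we have
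\[
F(ag(x))(v)=e^{-\sum_l\alpha_{i_l}(a)x_l}\,F(ah(x))(\bar u(x)v).
\]
This shows that \eqref{E:prop} is a case of \eqref{E:general}. Next, $V(Z)=U(\fu)\otimes Z$. For $D\in U(\fu)$ and $h\in T^+$, left equivariance shows that $F(h)(D\otimes z)$ is $W^L_z(h)$ times a polynomial in the $\alpha_i(h)$. A regular form takes values in a finite-dimensional subspace of $V(Z)$. The maps $h^{\pm1}$, $\bar u$, $k^{\pm1}$ and their derivatives have polynomial growth, by Proposition \ref{P:C} and \S\,\ref{SS:semialg}. So for a form $\zeta$ of any degree there are $c,m>0$ with
\[
|F(ag(x))(k^*\zeta)|\le c\,\|a\|^m(1+|x|)^m\,e^{-|x|\min_i\alpha_i(a)} .
\]
Hence \eqref{E:general} converges, locally uniformly in $a$, and has moderate growth.

Since $g(x)=k(x)\gamma$, the definition of $F$ gives
\[
d\bigl(F(ag(x))(k^*\zeta)\bigr)=F(ag(x))(k^*\nabla\zeta).
\]
By the estimate and \S\,\ref{SS:semialg}, the integral \eqref{E:general} vanishes on exact forms.

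Let $E\in\fg$. By \eqref{E:action}, replacing $\zeta$ by $E\zeta$ amounts to differentiating $F$ at $ag(x)$ on the right along $\Ad(g(x))^{-1}E$. This is the same as differentiating on the left along $\Ad(a)E$:
\begin{equation}\label{E:left}
\cW_{E\zeta}(a)=-\int_C\bigl(\mathsf l(\Ad(a)E)F\bigr)(ag(x))(k^*\zeta).
\end{equation}
For $E\in\fn$ the right side is $-\chi(\Ad(a)E)\cW_\zeta(a)$. For $E\in\fa$ it is $\partial_E\cW_\zeta(a)$, the estimate justifying differentiation under the integral sign. Lemma \ref{L:radial} completes the proof.
\end{proof}

\section{Principal series}\label{S:ps}

In this section $G$ is any group as in \S\,\ref{SS:setup}. The results will later be applied to $L$.

\subsection{Fine $K$-types}
Let $\Sigma$ be the system of indivisible roots of $\fa$, with longest Weyl element $w_0$ and half sum $\rho'$. Its simple roots $\alpha_\iota=\alpha_i|_\fa$ are indexed by the $\sigma$-orbits $\iota=\{i,\sigma(i)\}$. An orbit is a point, a pair of orthogonal nodes, or a pair of adjacent nodes. In these three cases we put
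\[
m_\iota=1,\ 2,\ 2\sqrt2\qquad\text{and}\qquad e_\iota=e_i,\quad e_i+e_{\sigma(i)},\quad\sqrt2\,(e_i+e_{\sigma(i)}),
\]
respectively. The elements $e_\iota$ and $f_\iota=\theta(e_\iota)$ are Chevalley generators of a semisimple subalgebra with root system $\Sigma$. Let $G'$ be the simply connected complex group with this Lie algebra. Put
\[
b_\iota=e_\iota+f_\iota,\qquad n_\iota=\exp(\pi\sqrt{-1}\,b_\iota/2)\in G'.
\]
The $n_\iota$ generate a finite group $M'$, which maps to $K$. It is an extension of the Weyl group of $\Sigma$ by the group generated by the $n_\iota^2=\alpha_\iota^\vee(-1)$.

Following \cite[\S\,4.3]{Vog81}, call a character $\delta$ of $M$ \emph{fine} if $d\delta$ vanishes on $\fm\cap[\fg,\fg]$. Call a finite-dimensional representation $\tau$ of $K$ \emph{fine} if $\fm$ acts by such a $d\delta$ and the eigenvalues of each $b_\iota$ lie in $\{0,\pm1\}$. If $\sigma(i)\ne i$, then $f_i+e_{\sigma(i)}$ acts by zero on a fine $\tau$, because it has non-zero weight under $\alpha_i^\vee-\alpha^\vee_{\sigma(i)}\in\fm$.

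Fix a fine $\tau$ and a non-zero functional $\ell$ on $\tau$ with $\ell(mz)=\delta(m)\ell(z)$ for $m\in M$. For $\beta\in\Sigma$, define $\epsilon_\beta\in\{0,1\}$ by $\delta(\beta^\vee(-1))=(-1)^{\epsilon_\beta}$. Since $n_\iota^2$ acts on $\tau$ as $1-2b_\iota^2$, we have
\begin{equation}\label{E:ell}
\ell\circ b_\iota=0\ \text{ if }\epsilon_{\alpha_\iota}=0,\qquad\ell\circ b_\iota^2=\ell\ \text{ if }\epsilon_{\alpha_\iota}=1 .
\end{equation}
A weight $\omega$ of $G'$ is \emph{adapted} to $\ell$ if
\[
\<\omega,\beta^\vee\>\in\{0,1,2\}\quad\text{and}\quad\<\omega,\beta^\vee\>\equiv\epsilon_\beta\pmod 2\qquad(\beta\in\Sigma^+).
\]
Twice the fundamental alcove is a fundamental domain for the Weyl group extended by twice the root lattice. Hence an adapted weight exists after replacing $\ell$ by $\ell\circ m^{-1}$ for a suitable $m\in M'$.

Assume that $\omega$ is adapted to $\ell$. Let $V_\omega$ be the irreducible $G'$-module of highest weight $\omega$, with highest weight vector $v_+$. Let $v_-\in V_\omega^*$ be the lowest weight vector with $\<v_+,v_-\>=1$. Define
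\[
j:\tau\longrightarrow V_\omega,\qquad j(z)=\sum_{m\in M'}\ell(m^{-1}z)\,mv_+ .
\]
This map commutes with $M'$, and its image lies in the span of the extremal weight vectors.

\begin{lm}\label{L:j}
The map $j$ commutes with every $b_\iota$, and $\<j(z),v_-\>=c\,\ell(z)$ for a constant $c>0$.
\end{lm}

\begin{proof}
The stabilizer of $\omega$ in $M'$ is generated by all the $n_\iota^2$ and by the $n_\iota$ with $\<\omega,\alpha_\iota^\vee\>=0$. These elements fix $\ell\otimes v_+$, by adaptedness and \eqref{E:ell}. This gives the second assertion.

For the first, fix $\iota$. An extremal weight vector generates an irreducible module of dimension at most $3$ under $e_\iota$ and $f_\iota$. So $j(z)$ is a sum of eigenvectors of $b_\iota$ with eigenvalues in $\{0,\pm1,\pm2\}$. We may assume that $b_\iota z=\lambda z$ with $\lambda\in\{0,\pm1\}$. Then $n_\iota$ acts on $z$, and hence on $j(z)$, by $(\sqrt{-1})^\lambda$. The eigenvalues that occur in $j(z)$ are therefore congruent to $\lambda$ modulo $4$, so they equal $\lambda$.
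\end{proof}

\subsection{Integrals of Givental type}\label{SS:giv}
Fix a reduced word $(\iota_1,\dots,\iota_R)$ of $w_0$, and enumerate $\Sigma^+$ by $\beta_l=s_{\iota_R}\cdots s_{\iota_{l+1}}\alpha_{\iota_l}$. For $t\in\R_+^R$ and $\lambda\in\fa^*$, put
\[
u(t)=\exp(t_1e_{\iota_1})\cdots\exp(t_Re_{\iota_R}),\qquad t^\lambda=\prod_lt_l^{\<\lambda,\beta_l^\vee\>}.
\]
Define $u^-(t)$ in the same way with the $f_\iota$. Let $A'$ be the positive torus of $G'$, and $\bar N'$ its real lower unipotent subgroup. We use three standard formulas \cite{BZ1,BZ2}; see also \cite{GLO,Rie,Lam}.
\begin{itemize}
\item For a suitable representative $\dot w_0$, there are unique $t'\in\R_+^R$ and $\gamma_t\in A'$ with $u(t)\in u^-(t')\dot w_0\gamma_t\bar N'$. We have $\gamma_t^\lambda=t^{-\lambda}$.
\item The Haar measure of the upper unipotent subgroup is $du=t^{\rho'}d^\times t$.
\item The sum $\varphi^-_\iota(t)=\sum_{\iota_l=\iota}t'_l$ is a non-zero Laurent polynomial in $t$ with non-negative coefficients. It is a ratio of two generalized minors of $u(t)$.
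\end{itemize}
Put $\varphi_\iota(t)=\sum_{\iota_l=\iota}t_l+\varphi_\iota^-(t)$. The set of pairs $(t,t')$ is closed in $\R^{2R}$. Indeed, a limit point gives a flag opposite to both standard flags, and this forces all coordinates to be positive. By \S\,\ref{SS:semialg}, every continuous semialgebraic function of $t$, and in particular each $t_l^{\pm1}$, is bounded by a power of $2+\sum_\iota\varphi_\iota(t)$.

For $\nu\in\fa^*$ and $h\in T^+$, set
\begin{equation}\label{E:Lambda}
\Lambda=d\delta+\rho+\tfrac12(\nu+w_0\nu+\omega-w_0\omega),\qquad Y_\iota(h)=\tfrac{m_\iota}2\bigl(\alpha_i(h)\alpha_{\sigma(i)}(h)\bigr)^{1/2}.
\end{equation}
Here $\Lambda$ is a linear form on $\fm\oplus\fa$. For $z\in\tau$ and an integer $r\ge0$, define
\begin{equation}\label{E:Phi}
\Phi^{(r)}_{\nu,z}(h)=h^\Lambda\int_{\R_+^R}e^{-\sum_\iota Y_\iota(h)\varphi_\iota(t)}\<j(z),u(t)v_-\>\,t^{(\nu-\omega)/2}(\log t^{\rho'})^r\,d^\times t .
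\end{equation}
By the bound above, this converges absolutely and is entire in $\nu$. We write $\Phi=\Phi^{(0)}$.

\subsection{Comparison with the Jacquet integral}
The function $f_{\nu,z}(nak)=a^{\nu+\rho}\ell(kz)$ belongs to the principal series $I(\delta,\nu)$. Let $n_0\in M'$ represent $w_0$. The Jacquet integral
\[
W_{\nu,z}(g)=\int_Nf_{\nu,z}(n_0^{-1}ng)\psi(n)^{-1}dn
\]
converges for strictly dominant ${\rm Re}\,\nu$. The Jacquet integral of any vector is entire in $\nu$, and it defines a non-zero element of $\Wh(I(\delta,\nu))$ for every $\nu$ \cite{Jac,Sch}, \cite[\S\,15.4]{Wal}.

Write $\nu_\beta=\<\nu,\beta^\vee\>$. According as $\beta$ is Weyl conjugate to a simple root with $m_\iota=1$, $2$ or $2\sqrt2$, put
\[
\Gamma_\beta(s)=\Gamma\bigl(\tfrac{s+1+\epsilon_\beta}2\bigr),\qquad\Gamma\bigl(\tfrac s2+1\bigr),\qquad2^{s/2}\,\Gamma\bigl(\tfrac s4+1\bigr)^2 .
\]
Let $a_0\in A'$ satisfy $\alpha_\iota(a_0)=m_\iota/2$.

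\begin{thm}\label{T:ps}
Suppose that $\omega$ is adapted to $\ell$. There is a constant $c\ne0$ such that, for all $z\in\tau$ and $h\in T^+$,
\begin{equation}\label{E:ps}
\prod_{\beta\in\Sigma^+}\Gamma_\beta(\nu_\beta)\prod_{\<\omega,\beta^\vee\>=2}\nu_\beta\cdot W_{\nu,z}(h)=c\,a_0^{(\nu-w_0\nu)/2}\,\Phi_{\nu,z}(h)
\end{equation}
as meromorphic functions of $\nu$.
\end{thm}

Both sides transform in the same way under $T^+\cap K^s$ and under the center. So in the proof we assume that $\fg$ is semisimple, identify $A$ with $A'$, and take $h=a\in A$. Let $(\cdot,\cdot)$ be the Killing form, $H_q$ an orthonormal basis of ${\rm Lie}(A)$, and $\Delta=\sum_q\partial_{H_q}^2$. For functions $\phi_z$ on $A$ depending linearly on $z\in\tau$, consider the equation
\begin{equation}\label{E:toda}
\Delta\phi_z=(\nu,\nu)\phi_z+\sum_\iota(\alpha_\iota,\alpha_\iota)\bigl(4Y_\iota^2\phi_z+2Y_\iota\phi_{b_\iota z}\bigr).
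\end{equation}

\begin{lm}\label{L:toda}
Both $a^{-\rho}W_{\nu,z}(a)$ and $a^{-\rho}\Phi_{\nu,z}(a)$ satisfy \eqref{E:toda}.
\end{lm}

\begin{proof}
Up to a term in $\fm\,U(\fm)$, which kills $\tau$, the Casimir element of $\fg$ is
\[
\sum_qH_q^2-2H_\rho+\sum_{\alpha>0}(\alpha,\alpha)e_\alpha f_\alpha ,
\]
where $H_\rho$ is dual to $\rho$. It acts on $I(\delta,\nu)$ by $(\nu,\nu)-(\rho,\rho)$. By \eqref{E:radial}, only simple roots contribute to its radial part. Writing $f_i=(f_i+e_{\sigma(i)})-e_{\sigma(i)}$, we find
\[
w_{e_if_iz}=-\alpha_i(a)\,w_{(f_i+e_{\sigma(i)})z}-\alpha_i(a)^2w_z .
\]
The first term vanishes unless $\sigma(i)=i$. Since $\sum_{i\in\iota}(\alpha_i,\alpha_i)=m_\iota^2(\alpha_\iota,\alpha_\iota)$, we obtain \eqref{E:toda} for $a^{-\rho}W_{\nu,z}$.

For $\Phi$ we work in $G'$. Put $\lambda_\pm=(\omega\pm\nu)/2$. On the open subset $u(\R_+^R)A'\bar N'$ of the split form, define
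\[
\xi_+(u(t)h\bar n)=e^{-\sum t_l}h^{\rho'+\lambda_+},\qquad\xi_-(u^-(t')\dot w_0h\bar n)=e^{-\sum t'_l}h^{\rho'+\lambda_-}.
\]
For $a\in A$, let $y_\iota=\alpha_\iota(a)$ and $\eta_\pm(g)=\xi_\pm(a^{\pm1}g)$. Then
\[
\mathsf l(e_\iota)\eta_+=y_\iota\eta_+,\qquad\mathsf l(f_\iota)\eta_-=y_\iota\eta_-,\qquad\mathsf l(H)\eta_\pm=\mp\partial_H\eta_\pm .
\]
By right equivariance, the Casimir element of $G'$ acts on $\eta_\pm$ by $(\lambda_\pm,\lambda_\pm)-(\rho',\rho')$. For left derivatives $\eta_1$ of $\eta_+$ and $\eta_2$ of $\eta_-$, put
\[
[\eta_1,\eta_2]=\int_{u(\R_+^R)}\eta_1(u)\eta_2(u)\,uv_-\,du\in V_\omega^* .
\]
The function $\eta_1(g)\eta_2(g)gv_-$ transforms on the right by the character $2\rho'$, so it is a density on the flag manifold. By \S\,\ref{SS:semialg}, its Lie derivatives have integral zero. This means that
\begin{equation}\label{E:parts}
[\mathsf l(E)\eta_1,\eta_2]+[\eta_1,\mathsf l(E)\eta_2]=E\,[\eta_1,\eta_2]\qquad(E\in{\rm Lie}(G')).
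\end{equation}

Let $\Psi(a)=[\eta_+,\eta_-]$. By \eqref{E:parts}, inserting $\mathsf l(H)$ in the first slot acts as $\frac12(H-\partial_H)$, and inserting it in the second slot acts as $\frac12(H+\partial_H)$. Also
\[
[\mathsf l(f_\iota)\eta_+,\eta_-]=(f_\iota-y_\iota)\Psi,\qquad[\eta_+,\mathsf l(e_\iota)\eta_-]=(e_\iota-y_\iota)\Psi .
\]
Insert the Casimir element of $G'$ in the first slot, in the form $\sum H_q^2+2H_{\rho'}+\sum(\beta,\beta)f_\beta e_\beta$. Insert it in the second slot, in the form $\sum H_q^2-2H_{\rho'}+\sum(\beta,\beta)e_\beta f_\beta$. Twice the sum of the two resulting equations says that $\Psi_0=a^{-2\rho'}\Psi$ satisfies
\[
\Delta\Psi_0+\Bigl(\sum_qH_q^2-(\omega,\omega)\Bigr)\Psi_0=(\nu,\nu)\Psi_0+\sum_\iota(\alpha_\iota,\alpha_\iota)(4y_\iota^2-2y_\iota b_\iota)\Psi_0 .
\]
Now pair with $j(z)$. The second term on the left disappears, because $j(z)$ is a sum of extremal weight vectors. By Lemma \ref{L:j}, $-\<j(z),b_\iota\Psi_0\>=\<j(b_\iota z),\Psi_0\>$. Finally, $\alpha_\iota(aa_0)=Y_\iota(a)$, and the formulas of \S\,\ref{SS:giv} give
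\begin{equation}\label{E:PsiPhi}
\<j(z),\Psi_0(aa_0)\>=a_0^{\Lambda-\rho}\,a^{-\rho}\Phi_{\nu,z}(a).
\end{equation}
The lemma follows.
\end{proof}

We call $\nu$ \emph{large} if it is real and all the $\nu_{\alpha_\iota}$ are sufficiently large. We write $a\to0$ when $\alpha_\iota(a)\to0$ for every $\iota$.

\begin{lm}\label{L:unique}
Let $\nu$ be large, and let $\phi$ be a smooth solution of \eqref{E:toda}. If each $a^{-w_0\nu}\phi_z(a)$ is bounded and tends to $0$ as $a\to0$, then $\phi=0$.
\end{lm}

\begin{proof}
Give $\tau^*$ a $K$-invariant norm. Then each $b_\iota$ is Hermitian, of norm at most $1$. Put $P=\|a^{-w_0\nu}\phi\|^2$ and $\mathcal D=\Delta+2\partial_{H_{w_0\nu}}$. By \eqref{E:toda},
\[
\mathcal DP\ge-qP,\qquad q=2\sum_\iota(\alpha_\iota,\alpha_\iota)\max(2Y_\iota-4Y_\iota^2,0).
\]
The operator $e^{s\mathcal D}$ is convolution with a Gaussian of mass one on ${\rm Lie}(A)$, with drift $2sH_{w_0\nu}$. Since $P$ and $q$ are bounded, $\mathcal DP+qP$ is a positive tempered distribution. Pairing it with these Gaussians and integrating in $s$ gives
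\[
P\le e^{s_0\mathcal D}P+(\sup P)\int_0^{s_0}e^{s\mathcal D}q\,ds .
\]
As $w_0\nu$ is strictly antidominant, $e^{s_0\mathcal D}P\to0$ pointwise as $s_0\to\infty$, by dominated convergence. Each summand of $q$ is an integrable function of the single variable $\log Y_\iota$. The time integral of a one-dimensional heat kernel with drift velocity $b$ is at most $1/|b|$. Hence $\int_0^\infty e^{s\mathcal D}q\,ds\le\frac12$ for large $\nu$. So $\sup P\le\frac12\sup P$, and $P=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:ps}]
By analytic continuation we may take $\nu$ large. We have
\[
a^{-\rho-w_0\nu}W_{\nu,z}(a)=\int_Nf_{\nu,z}(n_0^{-1}n)\psi(ana^{-1})^{-1}dn .
\]
This is bounded, and tends to $\int_Nf_{\nu,z}(n_0^{-1}n)\,dn$ as $a\to0$. The latter integral factors into integrals of rank one \cite{Sch}. If $\epsilon_{\alpha_\iota}=0$, then $\ell$ is invariant under the compact part of the rank one subgroup, and the factor is that of Gindikin--Karpelevich \cite[IV.6]{Hel}. If $\epsilon_{\alpha_\iota}=1$, the subgroup is locally ${\rm SL}_2(\R)$. By \eqref{E:ell}, a rotation by $\vartheta$ then takes $\ell$ to $\ell\cos\vartheta+\sqrt{-1}\,\ell b_\iota\sin\vartheta$. The odd term integrates to zero, and the factor is $\int_\R(1+x^2)^{-(s+2)/2}dx$, where $s$ is the rank one parameter. Altogether the limit is
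\begin{equation}\label{E:lim1}
c_1\prod_{\beta\in\Sigma^+}\frac{\Gamma((\nu_\beta+\epsilon_\beta)/2)}{\Gamma_\beta(\nu_\beta)}\cdot\ell(n_0^{-1}z),\qquad c_1\ne0 .
\end{equation}

Next, translate the variable in $\Psi(a)$ by $a^{-1}$, which preserves the totally positive flags. We obtain
\[
a^{-w_0\nu}\Psi_0(a)=\int_{\R_+^R}e^{-\sum_lt_l-\sum_\iota y_\iota^2\varphi_\iota^-(t)}\;a^{-w_0\omega}\,\bigl(a^{-1}u(t)v_-\bigr)\,t^{(\nu-\omega)/2}\,d^\times t .
\]
The highest weight of $V_\omega^*$ is $-w_0\omega$. So each weight component of $a^{-w_0\omega}(a^{-1}u(t)v_-)$ is a polynomial in $t$ times a monomial in the $y_\iota$ with non-negative exponents. The monomial is $1$ only for the highest component, which is $t^\omega\dot w_0v_-$. Since $\varphi_\iota^-$ is at least a positive multiple of a Laurent monomial, $y_\iota^me^{-y_\iota^2\varphi_\iota^-(t)}$ is bounded by a multiple of a monomial in the $t_l^{\pm1/2}$, uniformly in $y_\iota$. For large $\nu$, the integrand therefore has an integrable majorant independent of $a$. Thus $a^{-w_0\nu}\<j(z),\Psi_0(a)\>$ is bounded, and by Lemma \ref{L:j} its limit as $a\to0$ is
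\begin{equation}\label{E:lim2}
c_2\prod_{\beta\in\Sigma^+}\Gamma\Bigl(\frac{\nu_\beta+\<\omega,\beta^\vee\>}2\Bigr)\cdot\ell(n_0^{-1}z),\qquad c_2\ne0 .
\end{equation}

The $\Gamma$-factors in \eqref{E:lim2} agree with the numerators in \eqref{E:lim1}, except for an extra factor $\nu_\beta/2$ when $\<\omega,\beta^\vee\>=2$. By \eqref{E:PsiPhi}, there is $c\neq0$, independent of $\nu$, for which the two sides of \eqref{E:ps} have the same limit after multiplication by $a^{-\rho-w_0\nu}$. Their difference vanishes by Lemmas \ref{L:toda} and \ref{L:unique}.
\end{proof}

We now remove the assumption that $\ell$ has an adapted weight.

\begin{cor}\label{C:ps}
Let $\ell_1$ be a non-zero $M$-eigenfunctional on a fine $\tau$, and let ${\rm Re}\,\nu_1$ be dominant. Choose $m\in M'$ so that $\ell=\ell_1\circ m^{-1}$ has an adapted weight $\omega$. Put $\nu=m\nu_1$ and
\[
r=\#\{\beta\in\Sigma^+\mid\<\omega,\beta^\vee\>=2,\ \nu_\beta=0\}.
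\]
Then on $T^+$ the Jacquet integral attached to $(\ell_1,\nu_1,z)$ equals $c\,\Phi^{(r)}_{\nu,z}$, with $c\neq0$ independent of $z$.
\end{cor}

\begin{proof}
Let $W^\natural(\ell,\nu)$ be the Jacquet integral multiplied by $\prod_\beta\Gamma_\beta(\nu_\beta)$. We claim that, for any eigenfunctional $\ell$, the families $W^\natural(\ell\circ n_\iota^{-1},s_\iota\nu)$ and $W^\natural(\ell,\nu)$ differ by a nowhere vanishing entire factor.

In rank one we may take $\<\omega,\alpha_\iota^\vee\>=\epsilon_{\alpha_\iota}$. The integrand of \eqref{E:Phi} is then a multiple of $e^{-Y(t+1/t)}t^{\nu/2}$ times
\[
\ell(z)\qquad\text{or}\qquad t^{-1/2}\ell(z)-t^{1/2}\ell(b_\iota z).
\]
So the claim follows from Theorem \ref{T:ps}, \eqref{E:ell} and the substitution $t\mapsto1/t$. In general, the intertwining operator for $s_\iota$ maps $f_{\nu,z}$ to the vector attached to $(\ell\circ n_\iota^{-1},s_\iota\nu,z)$, times the rank one factor found above. It relates the two Jacquet functionals by a local coefficient, which equals that of the rank one subgroup \cite[\S\,3]{Shah}. Hence the ratio of the two Jacquet integrals is the same as in rank one. As $s_\iota$ permutes the other factors $\Gamma_\beta$, the claim follows.

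Each $\Gamma_\beta(s)$ is finite and non-zero for ${\rm Re}\,s\ge0$. By the claim and Theorem \ref{T:ps}, for small $s$ the function $\Phi_{\nu+s\rho',z}$ is $s^rc(s)$ times the Jacquet integral for $(\ell_1,\nu_1+sm^{-1}\rho',z)$. Here $c(s)$ is holomorphic and $c(0)\ne0$. The exponent $\Lambda$ does not depend on $s$, since $w_0\rho'=-\rho'$. Differentiating $r$ times at $s=0$ gives the assertion.
\end{proof}

\section{Generic representations}\label{S:generic}

\subsection{Standard modules}
We recall Vogan's classification from \cite[\S\S\,4.4, 6.5, 6.6, 8.2]{Vog81}. For its formulation with the functor $\cL$, see \cite[Chapters V, X, XI]{KV} and \cite[\S\,2]{SV}.

A \emph{$\theta$-stable datum} consists of a $\theta$-stable parabolic subalgebra with quasi-split Levi subgroup $L$ and nilradical $\fu$, together with a principal series $Z=I(\delta,\nu_1)$ of $L$. Here $\delta$ is fine, and $d\delta-\rho(\fu)$ is strictly positive on the roots of $\fu$. We always take ${\rm Re}\,\nu_1$ dominant, as we may after a Weyl conjugation in $L$. The associated \emph{standard module} is $\cL(Z)$.
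\begin{itemize}
\item[(S1)] Every irreducible $\pi$ is a composition factor of a standard module whose minimal $K$-types include those of $\pi$. The module $Z$ is generated by its fine $K_L$-types, each of which occurs once.
\item[(S2)] The minimal $K$-types $\tau$ of $\cL(Z)$ occur once. The bottom layer map puts them in bijection with the fine $K_L$-types $\tau_L\subset Z$. In particular, there is a bottom layer projection $p$ of $\tau$ onto $\tau_L$. By naturality, if a submodule $Z_1\subset Z$ contains $\tau_L$, then the image of $\cL(Z_1)$ contains $\tau$.
\item[(S3)] $\cL(Z)$ has the same composition factors as a module parabolically induced from an essentially discrete series representation. If two data are related by an element of $\bG$ whose conjugation action on the Levi subgroup is defined over $\R$, then the two discrete series lie in one $L$-packet, up to $G$-conjugacy.
\end{itemize}
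For the last assertion, note that after conjugation in $G$ the two data have the same Cartan subgroup and differ by an element of the imaginary Weyl group \cite[\S\,2]{She79}. The two discrete series then have the same infinitesimal and central characters.

\subsection{Non-vanishing}
We return to the setting of \S\,\ref{SS:levi}. Let $Z=I(\delta,\nu_1)$ be a principal series of $L$, with ${\rm Re}\,\nu_1$ dominant, and let $W^L$ be its Jacquet integral. Let $\tau_L\subset Z$ be a fine $K_L$-type, and let $p$ be a bottom layer projection of a $K$-type $\tau$ onto $\tau_L$.

Apply Corollary \ref{C:ps} to $L$, with $\ell_1$ the evaluation at the identity. From now on $\omega,\nu,r,j,\Lambda,Y_\iota,\varphi_\iota$ refer to $L$. By \eqref{E:prop}, $\cW_{\zeta_v}(a)$ is a fixed non-zero multiple of
\begin{align}\label{E:main}
\begin{split}
W_v(a)=\int_C\int_{\R_+^R}&(ah(x))^\Lambda\,e^{-\cE_a(x,t)}\,\<jp(k(x)^{-1}v),u(t)v_-\>\\
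&\times t^{(\nu-\omega)/2}(\log t^{\rho'})^r\,d^\times t\,d\mu(x),
\end{split}
\end{align}
where
\[
\cE_a(x,t)=\sum_{l=1}^d\alpha_{i_l}(a)x_l+\sum_\iota Y_\iota(ah(x))\varphi_\iota(t).
\]
For fixed $a$, the functions $Y_\iota(ah(x))^{-1}$ have polynomial growth in $x$. Hence $|x|$ and all $t_l^{\pm1}$ are bounded by a power of $2+\cE_a(x,t)$. So $\cE_a$ is proper on $C\times\R_+^R$, and \eqref{E:main} converges absolutely, even after multiplying the integrand by a polynomial in $x$.

\begin{prop}\label{P:nonzero}
If $W^L$ is non-zero on $\tau_L$, then $v\mapsto\cW_{\zeta_v}$ is injective on $\tau$.
\end{prop}

\begin{proof}
We use two facts about Whittaker modules, due to Kostant \cite{Kos}; see also \cite{Skr}.
\begin{itemize}
\item[(a)] A module with an infinitesimal character that is generated by a non-degenerate Whittaker vector has only one such vector, up to scalars.
\item[(b)] A $\fg$-module on which $E-\chi(E)$ is locally nilpotent for all $E\in\fn$ is generated by its Whittaker vectors.
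\end{itemize}

Regard $F$ as a $\tau_L^*$-valued function on $\Omega$. Let $\mathcal O$ be the ring of polynomial functions on the big cell $\bU^+\bQ/\bQ$, pulled back to $\Omega$. We first show that
\begin{equation}\label{E:module}
\mathcal O\cdot\mathsf l(U(\fg))F=\mathsf l(U(\fg))F .
\end{equation}
The left side is a $\fg$-module $\mathcal M$ to which (b) applies, and $F$ is a Whittaker vector in it. All elements of $\mathcal M$ are right $U^{-,s}$-invariant, so their left derivatives along $\fu^-$ vanish on $\Omega_L$. The elements of $\mathcal O$ are constant on $\Omega_L$, and $\fu^+$ acts on $F$ by scalars. Since $U(\fg)=U(\fu^-)U(\fl)U(\fu^+)$, restriction to $\Omega_L$ maps $\mathcal M$ into $\mathsf l(U(\fl))(F|_{\Omega_L})$. This $\fl$-module has an infinitesimal character, because $Z$ has one. By (a), every Whittaker vector in $\mathcal M$ agrees with a multiple of $F$ on $\Omega_L$, and hence on $\Omega$ by equivariance. Now (b) gives \eqref{E:module}.

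Suppose that the assertion fails. As $\tau$ is irreducible, $\cW$ then vanishes on the submodule generated by the classes of all the $\zeta_v$. By \eqref{E:left}, iterated, and \eqref{E:module}, the integral \eqref{E:main} remains zero when its integrand is multiplied by $P(n(x))$, for any $P\in\mathcal O$ and any $a\in A$.

Fix $a$ and $v$, and write the integrand of \eqref{E:main} as $e^{-\cE_a}B(x,t)$. For $s>0$, let $a_s\in A\cap[\bG,\bG]$ satisfy $\alpha_i(a_s)=s$ for all $i$. Replacing $a$ by $aa_s$ multiplies $\cE_a$ by $s$, and $B$ by a power of $s$. Thus
\[
\int_C\int_{\R_+^R}P(n(x))\,e^{-s\cE_a(x,t)}B(x,t)\,d^\times t\,d\mu(x)=0\qquad(s>0).
\]
By uniqueness of the Laplace transform, we may replace $e^{-s\cE_a}$ here by $\phi(\cE_a)$, for any $\phi\in C_c(\R)$. Since $\cE_a$ is proper, the function
\[
x\longmapsto\int_{\R_+^R}\phi(\cE_a(x,t))B(x,t)\,d^\times t
\]
is continuous with compact support on $C$. The functions $P(n(x))$ form a self-adjoint unital algebra that separates points, and $d\mu$ vanishes nowhere. By the Stone--Weierstrass theorem, the displayed function is zero.

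Letting $\phi(y)$ increase to $e^{-y}$, we see that the inner integral of \eqref{E:main} vanishes for every $x$, $a$ and $v$. Hence $F(ag(x))=0$, and by equivariance $F$ vanishes on $N^sA\,g(C)\,K_L^sU^{-,s}$. Since $C$ is open in a $K^s$-orbit, $g(C)K_L^sU^{-,s}$ contains $k'g(x_0)$ for all $k'\in K^s$ near $1$. As $N^sAK^s$ is open, $F$ vanishes on a non-empty open set. The real analytic functions $W^L_z$, for $z\in\tau_L$, then vanish on an open subset of $A_L$, and so everywhere. This contradicts the hypothesis.
\end{proof}

\subsection{The explicit formula}
Let $\pi$ be an irreducible generic representation of $G$. Choose a $\theta$-stable datum for $\pi$ as in (S1), with parabolic subalgebra $\fq_\pi$, Levi subgroup $L_\pi$ and standard module $X_\pi$. Let $J$ be such that ${\rm Lie}(\bQ)$ is $\bG$-conjugate to $\bar\fq_\pi$. Then \S\,\ref{S:flags} applies, and produces $C$, $\fq$ and $L$.

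Choose an element of $\bG$ that carries $\fq_\pi$ to $\fq$ and $\bar\fq_\pi$ to $\bar\fq$. It defines an inner twist from $L_\pi$ to $L$. Both groups are quasi-split, so we can adjust the element by the complex Levi subgroup to make this twist an isomorphism over $\R$. Transporting the datum of $\pi$, we get a $\theta$-stable datum $(\fq,Z)$. Put $X=\cL(Z)$.

\begin{thm}\label{T:main}
Every minimal $K$-type $\tau$ of $\pi$ is a minimal $K$-type of $X$. Let $p:\tau\to\tau_L\subset Z$ be as in {\rm(S2)}, define $W_v$ on $A$ by \eqref{E:main}, and put $W_v(nak)=\psi(n)W_{kv}(a)$. Then $v\mapsto W_v$ is an isomorphism from $\tau$ onto the $\tau$-isotypic part of the Whittaker model of $\pi$.
\end{thm}

\begin{proof}
Let $\cW\in\Wh(X)$ be obtained from the Jacquet integral $W^L$ by Theorem \ref{T:prop}. Since $W^L\ne0$, it is non-zero on some fine $K_L$-type, by (S1). By (S2) and Proposition \ref{P:nonzero}, $\cW\ne0$. So $X$ is generic, and $X_\pi$ is generic by (W1).

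By (W1), (W2) and (S3), the discrete series attached to $X$ and $X_\pi$ are generic members of one $L$-packet, hence equal. Thus $X$ and $X_\pi$ have the same composition factors, and $\pi$ is the only generic one. In particular, $\tau$ is a minimal $K$-type of $X$, and it occurs once.

An irreducible submodule of the image $\cW(X)$ is generic, so it is the Whittaker model of $\pi$. It contains $\tau$. Therefore $\cW$ maps the $\tau$-isotypic part of $X$ isomorphically onto that of the Whittaker model of $\pi$.

Let $Z_1$ be the kernel of $W^L$. By \eqref{E:general}, $\cW$ vanishes on the image of $\cL(Z_1)$. Since $\cW$ does not vanish on $\tau$, (S2) shows that $Z_1$ does not contain $\tau_L$. By Proposition \ref{P:nonzero}, the classes of the $\zeta_v$ span a copy of $\tau$ in $X$, necessarily the only one. As $\cW_{\zeta_v}$ is a fixed non-zero multiple of $W_v$, the theorem follows.
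\end{proof}

\section{Examples}\label{S:examples}

\subsection{Unitary groups}\label{SS:unitary}
Let $\bG=\GL_n(\C)$ with its usual pinning, and let $\theta$ be conjugation by the antidiagonal permutation matrix $J_n$. Then $G$ is the quasi-split unitary group in $n$ variables. Take $\bL=\GL_{n-1}\times\GL_1$ and the word $(1,\dots,n-1)$. The group $\bQ_x$ is the stabilizer of the line through $(x_1\cdots x_{n-1},\dots,x_{n-1},1)$. Hence
\[
C=\{x\in\R_+^{n-1}\mid x_ix_{n-i}=1\text{ for all }i\}.
\]
Let $h(x)={\rm diag}(x_1\cdots x_{n-1},\dots,x_{n-1},1)$, which lies in $K^s$. Let $c_i$ be the $i$-th column of $n(1,\dots,1)$, so that $J_nc_i=c_n-c_{n-i}$ with $c_0=0$. Let $g_0$ be the matrix with columns $c_i-\frac12c_n$ for $i<n$, followed by $c_n$. Then $g_0^{-1}J_ng_0={\rm diag}(-J_{n-1},1)$. So $g(x)=h(x)g_0$ satisfies Proposition \ref{P:C}(2), and $L$ is the product of the quasi-split unitary group in $n-1$ variables with ${\rm U}(1)$.

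We have $k(x)=h(x)\kappa^{-1}$, and $d\mu$ is a multiple of the Haar measure of $C$. If $v\in\tau$ has weight $\lambda$ under $T^+\cap K^s$, then \eqref{E:prop} becomes, up to a constant,
\[
\cW_{\zeta_v}(a)=\int_{\R_+^{\lfloor(n-1)/2\rfloor}}e^{-\sum_{i=1}^{n-1}\alpha_i(a)x_i}\,h(x)^{-\lambda}\,W^L_{p(\kappa v)}(ah(x))\prod_{i<n/2}d^\times x_i .
\]
This is a recursion for unitary groups of the kind anticipated in \cite{CC}. For $n=3$ and $Z$ in the discrete series, $W^L$ on the minimal type is a character times $e^{-\alpha_1}$. The integral then has the form $\int_0^\infty e^{-y(2x+1/x)}x^s\,d^\times x$, which is a $K$-Bessel function, as in \cite{KO}.

\subsection{The group $\GL_3(\R)$}
Let $\bG=\GL_3(\C)$, let $\theta(g)=D\,{}^tg^{-1}D$ with $D={\rm diag}(1,-1,1)$, and take $J=\emptyset$. Then $C$ is the curve
\[
n(x)=\begin{pmatrix}1&\coth s&\sinh s\\0&1&\cosh s\\0&0&1\end{pmatrix},\qquad s>0 .
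\]
It is swept out by the one-parameter group generated by $e_1+f_1$, and $h(x)$ is a constant times ${\rm diag}(1/\sinh s,\sinh s,1)$. The function $p(k(x)^{-1}v)$ is a homogeneous polynomial in $(\sinh s,\cosh s,1)$. For the monomial with exponents $(n_1,n_2,n_3)$, formula \eqref{E:main} is a character of $a$ times
\[
\int_0^\infty e^{-y_1\coth s-y_2\cosh s}(\sinh s)^{\lambda+n_1}(\cosh s)^{n_2}\,ds ,
\]
where $y_i=\alpha_i(a)$ and $\lambda=-\<\Lambda,\alpha_1^\vee\>$. Its Mellin transform in $(y_1,y_2)$ is
\[
\frac{\Gamma(s_1)\Gamma(s_2)\,\Gamma\bigl(\frac{s_1+\lambda+n_1+1}2\bigr)\Gamma\bigl(\frac{s_2-\lambda-n_1-n_2}2\bigr)}{2\,\Gamma\bigl(\frac{s_1+s_2-n_2+1}2\bigr)} .
\]
After a shift of $s_1,s_2$ and a rescaling of $y_1,y_2$, this is the kernel in Miyazaki's formula \cite{Miy}, \cite[\S\,5.2]{CC}.

\subsection{Mellin--Barnes integrals}\label{SS:MB}
For principal series of $\GL_n(\R)$ one can take $V_\omega=\wedge^m\C^n$. Then $r=0$, and the amplitudes in \eqref{E:Phi} are minors of $u(t)$. For the split group $E_8$, the two non-spherical families use the representations of dimensions $248$ and $3875$.

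For any group, $\<j(z),u(t)v_-\>$ is a polynomial in $t$. So $h^{-\Lambda}\Phi_{\nu,z}(h)$ is a finite linear combination of integrals
\[
\int_{\R_+^R}e^{-\sum_\iota Y_\iota\varphi_\iota(t)}\prod_lt_l^{\mu_l}\,d^\times t,\qquad\mu_l\in\C .
\]
Expand $\sum_\iota Y_\iota\varphi_\iota^-(t)=\sum_qc_qY_{\iota(q)}\prod_lt_l^{-b_{ql}}$ with $c_q>0$. Apply Mellin inversion to the exponential of each term, and integrate over $t$. The integral becomes
\[
\int\prod_q\Gamma(s_q)(c_qY_{\iota(q)})^{-s_q}\prod_{l=1}^R\Gamma(z_l)\,Y_{\iota_l}^{-z_l}\prod_q\frac{ds_q}{2\pi\sqrt{-1}},\qquad z_l=\mu_l+\sum_qb_{ql}s_q .
\]
The contours are vertical lines on which all $s_q$ and $z_l$ have positive real part. Such lines exist for all $\mu_l$. Otherwise, by the separation theorem, there would be a non-zero $\xi\in\R_{\ge0}^R$ with $\sum_lb_{ql}\xi_l\le0$ for all $q$. Then every $\varphi_\iota$ would stay bounded along $t_l=e^{-s\xi_l}$ as $s\to\infty$, contrary to \S\,\ref{SS:giv}. This extends the Mellin--Barnes representations of \cite{IO} to the fine $K$-types of all quasi-split real groups.

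\end{document}
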